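\documentclass[twoside]{article}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\newtheorem{Example}{Example}
\newtheorem{Definition}{Definition}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Equilibrium states and Gibbs states at high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We settle the question of uniqueness at high temperature for absolutely summable interactions on $\Z^d$. A shift-invariant interaction with $\sum_{A\ni0}\osc\Phi_A<1$ has exactly one equilibrium state, and this state is Bernoulli. Thus, for equilibrium states, the weight $|A|-1$ in Dobrushin's condition can be dropped.

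For Gibbs states the weight can be lowered to $(|A|-1)^{1/2}$, but not dropped. Both exponents, $0$ and $1/2$, are optimal. In particular, there is an invariant absolutely summable interaction with infinitely many Gibbs states at every finite temperature. A square-root criterion is also obtained for contractive Markov systems.
\end{abstract}

\section{Introduction}

In \cite{Wer}, Werner proved that the generalized Markov measure of an irreducible contractive Markov system (CMS), with Dini-continuous probabilities bounded away from zero, is the only equilibrium state of its energy function. His closing remarks point to two general issues. One is how much regularity the uniqueness of an equilibrium state really needs. The other is whether a unique equilibrium state is still a unique Gibbs state when the usual regularity is missing. We study both in the standard setting of the thermodynamic formalism, and return to CMSs at the end.

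Let $E$ be a finite alphabet and $V$ a countable set of sites. For $\sigma\in E^V$ and $A\subset V$, write $\sigma_A$ for the restriction of $\sigma$ to $A$. An {\it interaction} is a family $\Phi=(\Phi_A)$, indexed by the non-empty finite subsets of $V$, in which $\Phi_A$ is a real function of $\sigma_A$. All our interactions are {\it absolutely summable}, i.e. $\sum_{A\ni x}\|\Phi_A\|_\infty<\infty$ for every $x$. Put $\osc f:=\max f-\min f$ and, for $\alpha\in\mathbb R$,
\[
\|\Phi\|_\alpha:=\sup_{x\in V}\sum_{A\ni x,\ |A|\ge2}(|A|-1)^\alpha\osc\Phi_A .
\]
For a finite $\Lambda\subset V$ and $\tau\in E^V$, let $\gamma^\tau_\Lambda$ be the probability measure on $E^\Lambda$ proportional to $\exp H^\tau_\Lambda$, where
\[
H_\Lambda^\tau(\sigma):=\sum_{A\cap\Lambda\neq\emptyset}\Phi_A(\sigma_\Lambda\tau_{V\setminus\Lambda}).
\]
A {\it Gibbs state} is a probability measure on $E^V$ under which, for every finite $\Lambda$, the conditional law of $\sigma_\Lambda$ given $\sigma_{V\setminus\Lambda}=\tau_{V\setminus\Lambda}$ is $\gamma^\tau_\Lambda$. Gibbs states exist by compactness.

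Let $V=\Z^d$, with shifts $(S^t\sigma)_x:=\sigma_{x+t}$. We call $\Phi$ {\it invariant} if $\Phi_{A+t}=\Phi_A\circ S^t$ for all $A$ and $t$. Then $\|\Phi\|_0<\infty$, and the {\it energy function} $u_\Phi:=\sum_{A\ni0}\Phi_A/|A|$ is continuous. An {\it equilibrium state} is a shift-invariant probability measure $\mu$ which maximizes $h_\mu(S)+\mu(u_\Phi)$. The maximum is the {\it pressure}. The following results are classical.

\begin{theo}\label{known}
(i) The equilibrium states of an invariant interaction are exactly its shift-invariant Gibbs states.\\
(ii) If $\|\Phi\|_1<2$, then $\Phi$ has a unique Gibbs state.
\end{theo}

Part (i) is due to Dobrushin, Lanford and Ruelle. Part (ii) is Dobrushin's theorem \cite{Do} in the form given by Simon \cite{Si}. Proofs are in Chapters 15 and 8 of \cite{Ge}. For the Bernoulli property under Dobrushin's condition see the recent paper \cite{Au}.

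Part (i) holds for all invariant interactions, whereas (ii) says nothing about $\beta\Phi$, however small the inverse temperature $\beta>0$, if $\|\Phi\|_1=\infty$. The weight $|A|-1$ is known to be unnecessary when each $\Phi_A$ is a multiple of a product of spins or of occupation variables (see \cite{EF}). However, expanding a general $\Phi_A$ into such products can cost a factor exponential in $|A|$. Indeed, Dobrushin and Martirosyan \cite{DM} showed that high-temperature analyticity fails without exponential weights; see also \cite[\S2.6]{EFS}. The more recent spectral conditions \cite{EKZ,AJKPV} bound the discrete Hessian of the energy at every configuration, and for a general $\Phi_A$ this again costs a factor $|A|$. The next example shows that, without invariance, some weight is needed.

\begin{Example}\label{tree}
Let $V$ be the rooted tree in which every vertex has $n$ children, $n$ odd, and let $E=\{-1,1\}$. To the set formed by a vertex $x$ and its children attach the term $\lambda\sigma_x\sgn(\sum_y\sigma_y)$, where $y$ runs over the children. Then $\|\Phi\|_\alpha=4\lambda n^\alpha$.

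Let $\Lambda$ consist of the first $k$ generations and let $\tau\equiv1$. The exponential of each term sums over $\sigma_x$ to the constant $2\cosh\lambda$. Hence, under $\gamma_\Lambda^\tau$, the generations are produced one after another from the boundary towards the root, and the spins within a generation are independent. Their means evolve by $m\mapsto g_n(m)\tanh\lambda$, where $g_n(m)$ is the expected majority of $n$ independent spins of mean $m$. The function $g_n$ is increasing, with $g_n(0)=0$ and $g_n'(0)\sim\sqrt{2n/\pi}$.

Take $\lambda=\frac32n^{-1/2}$ and $n$ large. Then $0$ is a repelling fixed point, so the mean of the root stays bounded away from $0$ as $k\to\infty$. By symmetry, there are at least two Gibbs states. Here $\|\Phi\|_{1/2}=6$, and $\|\Phi\|_0$ is arbitrarily small.
\end{Example}

This leaves the following questions, which to our knowledge have not been answered. Given an invariant interaction $\Phi$, does $\beta\Phi$ have a unique equilibrium state for all small $\beta$? Does it have a unique Gibbs state?

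We prove that the first answer is yes: $\|\Phi\|_0<1$ suffices, for every alphabet and every dimension (Theorem \ref{eq}). The second answer is no (Theorem \ref{counter}). It becomes yes if $\|\Phi\|_{1/2}<\infty$, and then invariance is not needed (Theorem \ref{gibbs}). So the critical exponent is $\alpha=0$ for equilibrium states and $\alpha=1/2$ for Gibbs states (Corollary \ref{sharp}). The diameters of the sets $A$ play no role, and no modulus of continuity is imposed on $u_\Phi$.

The positive results rest on two variance inequalities in finite volume (Proposition \ref{main}). We state them with the following notation.

\begin{Definition}
Let $\Lambda$ be finite. For $f:E^\Lambda\to\mathbb R$, let $\delta_x(f)$ be the largest change of $f$ caused by changing the coordinate $x$ alone. For probability measures $\nu,\nu'$ on $E^\Lambda$, put
\[
\bar d(\nu,\nu'):=|\Lambda|^{-1}\sup\{|\nu(f)-\nu'(f)|:\ \delta_x(f)\le1\mbox{ for all }x\}.
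\]
By Kantorovich duality, this is the least expected fraction of disagreements in a coupling. For shift-invariant measures, $\bar d$ is the limit of the distances of their marginals on large cubes.
\end{Definition}

\section{Main part}

We begin with a finite set $\Lambda$. For a finite measure $m$ on $E^\Lambda$, not necessarily normalized, put
\[
\Var_m(f):=\inf_{c\in\mathbb R}m\big((f-c)^2\big),\qquad
\mathcal D_m(f):=\sum_{x\in\Lambda}\ \inf_{g:\,\delta_x(g)=0}m\big((f-g)^2\big).
\]
As functions of $m$, both are increasing, homogeneous of degree one and superadditive. A {\it pinning} of $m$ is a non-zero measure proportional to the restriction of $m$ to a set $\{\sigma_U=a\}$, where $U\subset\Lambda$ may be empty. A pinning of a pinning is a pinning.

\begin{Definition}
For a finite family of sets $B_i\subset\Lambda$ with weights $w_i\ge0$, let $\|w\|:=\max_x\sum_{i:\,x\in B_i}w_i$. We say that $m$ has {\it property} $(P_C)$ if
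\begin{align}
\Var_m\Big(\sum_iw_i\psi_i\Big)&\le C\|w\|\sum_iw_i\Var_m(\psi_i),\label{P1}\\
\Var_m(f)&\le C\,\mathcal D_m(f)\label{P2}
\end{align}
for all such families, all functions $\psi_i$ of $\sigma_{B_i}$ and all functions $f$.
\end{Definition}

The property is unaffected by multiplying $m$ by a positive number. Inequality (\ref{P1}) extends to absolutely convergent series by passing to the limit.

\begin{lemma}\label{basic}
(i) Every product measure has $(P_1)$.\\
(ii) If a probability measure $\nu$ has $(P_C)$, then
\begin{align}
\sum_iw_i\Var_\nu\big(\nu[f|\sigma_{B_i}]\big)&\le C\|w\|\Var_\nu(f),\label{dual}\\
\Var_\nu(f)&\le\frac C4\sum_x\delta_x(f)^2.\label{lip}
\end{align}
\end{lemma}

\begin{proof}
Part (i) consists of the variance drop lemma of \cite{MB} and the Efron--Stein inequality. We recall the argument. For a product probability measure, let $f=\sum_{U\subset\Lambda}f^U$ be the orthogonal decomposition in which $f^U$ depends only on $\sigma_U$ and has mean zero in each of these coordinates. Then
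\[
\Var(f)=\sum_{U\ne\emptyset}\|f^U\|_2^2\le\sum_U|U|\,\|f^U\|_2^2=\mathcal D(f).
\]
Moreover, $\psi_i^U=0$ unless $U\subset B_i$. So, for $U\neq\emptyset$, the Cauchy--Schwarz inequality gives $\|\sum_iw_i\psi_i^U\|_2^2\le\|w\|\sum_iw_i\|\psi_i^U\|_2^2$. Summing over $U$ gives (\ref{P1}).

For (ii), put $\psi_i:=\nu[f|\sigma_{B_i}]$ and let $X$ be the left side of (\ref{dual}). By (\ref{P1}),
\[
X=\Cov_\nu\Big(f,\sum_iw_i\psi_i\Big)\le\big(\Var_\nu(f)\,C\|w\|X\big)^{1/2},
\]
which is (\ref{dual}). To get (\ref{lip}) from (\ref{P2}), take for $g$ the average of the maximum and the minimum of $f$ over the coordinate $x$.
\end{proof}

We now switch the interaction on in small steps. To first order, each step replaces the measure by a mixture of its own pinnings. The variance between the components of this mixture is exactly the kind of quantity that (\ref{dual}) controls, whatever the sizes of the sets.

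\begin{prop}\label{main}
Let $H=\sum_iH_i$ be an absolutely convergent sum in which $H_i$ is a function of $\sigma_{A_i}$, $A_i\subset\Lambda$. Suppose that
\[
\sum_{i:\ x\in A_i,\ |A_i|\ge2}\osc H_i\le\eps<1\quad\mbox{for all }x\in\Lambda.
\]
Let $\mu_H$ be the probability measure proportional to $e^H$. Then every pinning of $\mu_H$ has $(P_C)$ with $C=1/(1-\eps)$.
\end{prop}

\begin{proof}
By merging terms with the same set, we may assume that the sum is finite. Absorb the terms with $|A_i|\le1$ into a product measure $\rho$, and let $H$ now denote the sum of the others. After subtracting constants, $0\le H_i\le\osc H_i$, and $\mu_H$ is proportional to $e^H\rho$.

Fix $N\in\mathbb N$ and put $s:=1/N$, $h:=\max H$ and $m_k:=e^{ksH}\rho$. Define
\[
C_0:=1,\qquad C_{k+1}:=C_k(1+s\eps C_k)e^{s^2h^2}.
\]
We claim that every pinning of $m_k$ has $(P_{C_k})$. For $k=0$ this is Lemma \ref{basic} (i), since pinnings of $\rho$ are product measures.

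Assume the claim for $k$. Every pinning of $m_{k+1}$ is proportional to $e^{sH}\nu$, where $\nu$ is a normalized pinning of $m_k$. Consider
\begin{equation}\label{mix}
m:=(1+sH)\nu=\nu+\sum_i\sum_{a\in E^{A_i}}sH_i(a)\,1_{\{\sigma_{A_i}=a\}}\,\nu .
\end{equation}
Every non-zero summand on the right is a pinning of $m_k$, and so has $(P_{C_k})$. Let $Q(f)$ be the sum of the variances of $f$ with respect to these summands, that is,
\[
Q(f)=\Var_\nu(f)+s\sum_i\nu\big(H_i\Var_\nu(f|\sigma_{A_i})\big).
\]
By superadditivity, $Q(f)\le\Var_m(f)$. In the other direction, (\ref{dual}) with the weights $\osc H_i$ gives
\begin{align*}
\Var_m(f)&\le m\big((f-\nu(f))^2\big)\\
&=Q(f)+s\sum_i\nu\Big(H_i\,\big(\nu[f|\sigma_{A_i}]-\nu(f)\big)^2\Big)\\
&\le Q(f)+s\eps C_k\Var_\nu(f)\ \le\ (1+s\eps C_k)\,Q(f).
\end{align*}
Adding (\ref{P1}) and (\ref{P2}) over the summands of (\ref{mix}), and using superadditivity, we obtain
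\[
Q\Big(\sum_iw_i\psi_i\Big)\le C_k\|w\|\sum_iw_i\Var_m(\psi_i),\qquad Q(f)\le C_k\mathcal D_m(f).
\]
Hence $m$ has $(P_C)$ with $C=C_k(1+s\eps C_k)$. Since $m\le e^{sH}\nu\le e^{s^2h^2}m$, the measure $e^{sH}\nu$ has $(P_{C_{k+1}})$. This proves the claim.

Since $C_k\ge1$, the recursion implies $C_{k+1}^{-1}\ge C_k^{-1}-s\eps-s^2h^2$. Therefore $C_N^{-1}\ge1-\eps-h^2/N$. As $m_N=e^H\rho$, it remains to let $N\to\infty$.
\end{proof}

We shall combine Proposition \ref{main} with an elementary identity. If $H^s=(1-s)H^0+sH^1$, and $\mu_s$ is $\mu_{H^s}$ conditioned on a fixed non-empty set, then
\begin{equation}\label{der}
\mu_1(f)-\mu_0(f)=\int_0^1\Cov_{\mu_s}(f,H^1-H^0)\,ds .
\end{equation}
For an interaction $\Phi$ and $x\in\Lambda$, we write
\[
\lambda_A:=\osc\Phi_A,\qquad e_x(\Lambda):=\sum_{A\ni x,\ A\not\subset\Lambda}\lambda_A\le\|\Phi\|_0 .
\]

\begin{theo}\label{eq}
Let $\Phi$ be an invariant interaction on $\Z^d$ with $\|\Phi\|_0\le\eps<1$.\\
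(i) $\Phi$ has a unique equilibrium state $\mu^\Phi$.\\
(ii) The shift action with the measure $\mu^\Phi$ is isomorphic to a Bernoulli shift.\\
(iii) If $\Psi$ is another invariant interaction with $\|\Psi\|_0\le\eps$, then
\[
\bar d(\mu^\Phi,\mu^\Psi)\le\frac1{4(1-\eps)}\sum_{A\ni0}\osc(\Phi_A-\Psi_A).
\]
\end{theo}

\begin{proof}
Fix a finite $\Lambda$ and boundary conditions $\tau,\tau'$. Put $H^0:=H_\Lambda^\tau$, $H^1:=H_\Lambda^{\tau'}$ and $\mu_s:=\mu_{H^s}$. Proposition \ref{main} applies to every $H^s$.

We have $H^1-H^0=\sum_A\lambda_A\psi_A$, where $A$ runs over the sets meeting both $\Lambda$ and its complement, $\psi_A$ is a function of $\sigma_{A\cap\Lambda}$, and $|\psi_A|\le1$. Let $f$ satisfy $\delta_x(f)\le1$ for all $x$. By (\ref{P1}) and (\ref{lip}),
\[
\Var_{\mu_s}(H^1-H^0)\le\frac1{1-\eps}\sum_{x\in\Lambda}e_x(\Lambda),\qquad
\Var_{\mu_s}(f)\le\frac{|\Lambda|}{4(1-\eps)} .
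\]
So (\ref{der}) and the Cauchy--Schwarz inequality give
\begin{equation}\label{dbar}
\bar d(\gamma_\Lambda^\tau,\gamma_\Lambda^{\tau'})\le b(\Lambda):=\frac1{2(1-\eps)}\Big(\frac1{|\Lambda|}\sum_{x\in\Lambda}e_x(\Lambda)\Big)^{1/2}.
\end{equation}
By invariance, $e_x(\Lambda)$ is uniformly small when $x$ is far from the complement of $\Lambda$. Hence $b(\Lambda)\to0$ along every F{\o}lner sequence, in particular along cubes.

The marginal of a Gibbs state on $\Lambda$ is a mixture of the measures $\gamma_\Lambda^\tau$. So the marginals of any two Gibbs states are within $b(\Lambda)$ of each other. Two shift-invariant Gibbs states therefore have $\bar d$-distance zero and coincide. With Theorem \ref{known} (i), this proves (i).

Likewise, the conditional law of $\sigma_\Lambda$ under $\mu^\Phi$, given all the other coordinates, is within $b(\Lambda)$ of its unconditional law. A process for which this distance tends to zero along F{\o}lner sequences is called F{\o}lner independent. Such a process is finitely determined \cite{Ad}, and hence isomorphic to a Bernoulli shift \cite{OW}. This proves (ii).

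For (iii), let $H^0$ and $H^1$ be the functions $H_\Lambda^\tau$ of $\Phi$ and of $\Psi$, and put $\Delta:=\sum_{A\ni0}\osc(\Phi_A-\Psi_A)$. A function of oscillation at most $1$ has variance at most $1/4$. So (\ref{P1}), with the weights $\osc(\Phi_A-\Psi_A)$, gives
\[
\Var_{\mu_s}(H^1-H^0)\le\frac{\Delta^2|\Lambda|}{4(1-\eps)}.
\]
As before, $\bar d(\mu_0,\mu_1)\le\Delta/(4(1-\eps))$. Now apply (\ref{dbar}) to both interactions and let the cube $\Lambda$ grow.
\end{proof}

Estimate (\ref{dbar}) controls the influence of the boundary only on average over the sites. To control it at a given site, we use a recursion like Dobrushin's, with a Euclidean norm in place of a sum.

Let $V$ be any countable set, $\eps:=\|\Phi\|_0<1$ and $c:=1/(2\sqrt{1-\eps})$. For a finite $\Lambda$, let $\mathcal H_\Lambda$ be the set of all sums $H=\sum_{A\cap\Lambda\ne\emptyset}H_A$ in which $H_A$ is a function of $\sigma_{A\cap\Lambda}$ with values in $[\min\Phi_A,\max\Phi_A]$. This set is convex, contains every $H_\Lambda^\tau$, and is closed under substituting a fixed letter for a coordinate. Proposition \ref{main} applies to all its members.

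\begin{lemma}\label{rec}
Let $g:E^\Lambda\to\mathbb R$. For $y\in\Lambda$, put
\[
v_y:=\sup\big\{\delta_y\big(\mu_H[g|\sigma_U]\big):\ H\in\mathcal H_\Lambda,\ y\in U\subset\Lambda\big\},
\]
and put $v_y:=0$ for $y\notin\Lambda$. Then, for all $y\in\Lambda$,
\[
v_y\le\delta_y(g)+c\sum_{A\ni y}\lambda_A\Big(\sum_{x\in A\setminus\{y\}}v_x^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $H$ and $U\ni y$, and let $a,a'\in E^U$ differ only at $y$. Let $H^0$ and $H^1$ arise from $H$ by substituting $a_y$ and $a'_y$, respectively, for $\sigma_y$. Then $H^s\in\mathcal H_\Lambda$. Put $\mu_s:=\mu_{H^s}(\,\cdot\,|\sigma_U=a)$. We have
\[
\mu_0(g)=\mu_H[g|\sigma_U=a],\qquad\big|\mu_1(g)-\mu_H[g|\sigma_U=a']\big|\le\delta_y(g).
\]
Moreover, $H^1-H^0=\sum_{A\ni y}D_A$, where $|D_A|\le\lambda_A$ and, under $\mu_s$, the term $D_A$ is a function of $\sigma_B$ with $B:=(A\cap\Lambda)\setminus U$.

The function $\mu_s[g|\sigma_B]$ is $\mu_{H^s}[g|\sigma_{U\cup B}]$ evaluated at $\sigma_U=a$. So changing a coordinate $x\in B$ changes it by at most $v_x$. By (\ref{lip}),
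\[
|\Cov_{\mu_s}(g,D_A)|=\big|\Cov_{\mu_s}(\mu_s[g|\sigma_B],D_A)\big|\le c\lambda_A\Big(\sum_{x\in B}v_x^2\Big)^{1/2}.
\]
Sum over $A\ni y$ and apply (\ref{der}).
\end{proof}

\begin{theo}\label{gibbs}
Let $\Phi$ be an interaction on a countable set $V$ such that
\[
\|\Phi\|_0<1\quad\mbox{and}\quad\|\Phi\|_{1/2}<2\sqrt{1-\|\Phi\|_0}.
\]
Then $\Phi$ has a unique Gibbs state. In particular, this holds if $\|\Phi\|_{1/2}<2\sqrt2-2$.
\end{theo}

\begin{proof}
By assumption, $q:=c\|\Phi\|_{1/2}<1$. Let $\Lambda_n$ be finite sets increasing to $V$. Let $v^n_y$ be the supremum, over all $\tau$ and $\tau'$, of the numbers $v_y$ belonging to $g=H_{\Lambda_n}^{\tau'}-H_{\Lambda_n}^\tau$. It is finite, because $|g|\le\eps|\Lambda_n|$. By Lemma \ref{rec},
\begin{equation}\label{vn}
v_y^n\le2e_y(\Lambda_n)+c\sum_{A\ni y}\lambda_A\Big(\sum_{x\in A\setminus\{y\}}(v^n_x)^2\Big)^{1/2}\quad\mbox{for }y\in\Lambda_n.
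\end{equation}
Taking the maximum over $y$ gives $v^n_y\le2\eps/(1-q)$. Put $\bar v_y:=\limsup_nv_y^n$. For fixed $y$, we have $e_y(\Lambda_n)\to0$, and the terms of the series in (\ref{vn}) are dominated by a constant multiple of $\lambda_A(|A|-1)^{1/2}$. Hence $\bar v_y\le q\sup_x\bar v_x$ for every $y$, and so $\bar v=0$.

Let $f$ be a function of $\sigma_B$ for a finite $B$, and let $\Lambda_n\supset B$. Interpolate between $H^0=H^\tau_{\Lambda_n}$ and $H^1=H^{\tau'}_{\Lambda_n}$. Since $\Cov_{\mu_s}(f,g)=\Cov_{\mu_s}(f,\mu_s[g|\sigma_B])$, formulas (\ref{der}) and (\ref{lip}) give
\[
\sup_{\tau,\tau'}\big|\gamma_{\Lambda_n}^{\tau}(f)-\gamma_{\Lambda_n}^{\tau'}(f)\big|\le c\|f\|_\infty\Big(\sum_{x\in B}(v_x^n)^2\Big)^{1/2}\longrightarrow0 .
\]
Thus all Gibbs states agree on $f$. The last assertion follows from $\|\Phi\|_0\le\|\Phi\|_{1/2}$.
\end{proof}

By Example \ref{tree}, the constant $2$ in Theorem \ref{gibbs} cannot be replaced by any number larger than $6$. We now show that invariance does not allow a smaller exponent. An invariant interaction cannot single out a tree in the lattice. We therefore let each generation of the tree encode both the positions and the signs of the preceding one.

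\begin{theo}\label{counter}
Let $|E|=4$ and $d\ge1$. There is an invariant interaction $\Phi$ on $\Z^d$, with $\|\Phi\|_\alpha<\infty$ for all $\alpha<1/2$, such that $\beta\Phi$ has infinitely many extreme Gibbs states for every $\beta>0$.
\end{theo}

\begin{proof}
Write $\sigma_x=(\xi_x,\eta_x)\in\{-1,1\}\times\{0,1\}$, and call $\xi_x$ the spin at $x$. Identify $\Z$ with the first axis of $\Z^d$. A site $x$ has {\it type} $j\ge1$ if $\eta_x=\dots=\eta_{x+j-1}=1$ and $\eta_{x+j}=0$. No site has two types. Put
\[
n_j:=2^{j^2},\qquad a_j:=2^{j^{3/2}}n_j^{-1/2}.
\]

{\it The sets.} Let $L_1:=\{0\}$. Given a finite $L_j\subset\Z$, choose $W_j\subset\Z$ with $n_j$ elements such that the sets $L_j-w$, $w\in W_j$, are disjoint. Every element of $T_j:=L_j-W_j$ is then uniquely of the form $x-w$. Fix a bijection between $W_j$ and $\{-1,1\}^{j^2}$.

Next choose disjoint sets $R_{j,0},\dots,R_{j,j^2}\subset\Z$ with $n_j$ elements each. Take the points of their union $R_j$ so large and so far apart that
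\begin{itemize}
\item their mutual distances exceed $j+1$,
\item the sets $T_j+r$, $r\in R_j$, are disjoint, and
\item $L_{j+1}:=T_j+R_j$ satisfies $\min L_{j+1}>\max L_j$.
\end{itemize}
Note that $|T_j|=2^{O(j^3)}$.

{\it The interaction.} Let $Y_{j,i}$ be the sum of the spins at those sites of $R_{j,i}$ which have type $j+1$. If one of $Y_{j,0},\dots,Y_{j,j^2}$ vanishes, put $\varphi_j:=0$. Otherwise, let $w\in W_j$ correspond to $(\sgn Y_{j,1},\dots,\sgn Y_{j,j^2})$, and put
\[
\varphi_j:=\min\Big\{1,\ n_j^{-1/2}\min_i|Y_{j,i}|\Big\}\,\sgn(Y_{j,0})\ \xi_w\,1_{\{w\text{ has type }j\}}.
\]
For fixed $\eta$, this function depends only on spins of types $j$ and $j+1$. Flipping a spin of type $j+1$ changes it by at most $4n_j^{-1/2}$. Indeed, at most one sum $Y_{j,i}$ changes, and it changes by $2$. If its sign is preserved, only the first factor of $\varphi_j$ moves. Otherwise $|\varphi_j|\le2n_j^{-1/2}$ both before and after the flip.

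The function $\varphi_j$ depends on the coordinates in $A_j:=(W_j\cup R_j)+\{0,\dots,j+1\}$, and $|A_j|\le(j+2)(j^2+2)n_j$. Let $\Phi$ consist of the terms $(a_j/n_j)\,\varphi_j\circ S^t$, attached to the sets $A_j+t$, for $j\ge1$ and $t\in\Z^d$. We call $j$ the level of such a term. For $0\le\alpha<1/2$,
\[
\sum_j|A_j|^{1+\alpha}\frac{a_j}{n_j}\le\sum_j\big((j+2)(j^2+2)\big)^{2}\,2^{j^{3/2}-(1/2-\alpha)j^2}<\infty .
\]
So $\Phi$ is absolutely summable, and $\|\Phi\|_\alpha<\infty$ for all $\alpha<1/2$.

{\it The patterns.} Fix $k\ge1$ and arbitrary signs $z_x$, $x\in L_k$. Extend $z$ from $L_j$ to $L_{j+1}$, for $j\ge k$, as follows. For $t=x-w\in T_j$, let $z$ equal $z_x$ on $t+R_{j,0}$, and let it equal the $i$th sign of $w$ on $t+R_{j,i}$, $1\le i\le j^2$.

Let $G_j$ be the event that, for all $t\in T_j$ and all $i$, the sum $Y_{j,i}\circ S^t$ has modulus at least $\sqrt{n_j}$ and has the sign which $z$ takes on $t+R_{j,i}$. This event depends on finitely many coordinates and involves only $\eta$ and spins of type $j+1$. On $G_j$,
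\begin{equation}\label{field}
\varphi_j\circ S^{x-w}=z_x\xi_x1_{\{x\text{ has type }j\}}\quad\mbox{for all }x\in L_j,\ w\in W_j.
\end{equation}

{\it The estimates.} Fix $\beta>0$ and a Gibbs state $\mu$ of $\beta\Phi$. For $J\ge k$, let $\mu_J$ be $\mu$ conditioned on the event that $\xi=z$ on $L_{J+1}$. By absolute summability, there is $p>0$, independent of $J$, such that each value of each $\eta_x$ has conditional $\mu_J$-probability at least $p$ given all the other variables.

Let $Z_j$ be the event that each of the sets $t+R_{j,i}$, $t\in T_j$, contains at least $N_j:=p^{j+2}n_j/2$ sites of type $j+1$. Within one such set, the windows of length $j+2$ which decide this type are disjoint. So the number of these sites dominates a binomial variable with parameters $n_j$ and $p^{j+2}$. By Hoeffding's inequality,
\begin{equation}\label{types}
\mu_J(Z_j^c)\le(j^2+1)|T_j|\exp(-p^{2j+4}n_j/2).
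\end{equation}

Let $k\le j<J$, and let $X$ be the set of sites of type $j+1$ in $L_{j+1}$. Condition on $\eta$ and on all spins outside $X$. This decides $Z_j$ and $G_{j+1}$; suppose that both occur. For $x\in X$, change $\xi_x$ from $-z_x$ to $z_x$. By (\ref{field}), the sum of the terms of level $j+1$ increases by $2a_{j+1}$. The sum of the terms of level $j$ changes by at most
\[
|R_j|\,\frac{a_j}{n_j}\,4n_j^{-1/2}=4(j^2+1)a_jn_j^{-1/2},
\]
which is less than $a_{j+1}$ for large $j$. No other term changes. Hence, whatever the other spins are, $z_x\xi_x$ has conditional mean at least $m_j:=\tanh(\beta a_{j+1}/2)$. So $(z_x\xi_x)_{x\in X}$ stochastically dominates independent signs of mean $m_j$.

By the choice of the parameters,
\[
N_jm_jn_j^{-1/2}\ge2^{j^{3/2}-O(j)},\qquad N_jm_j^2\ge2^{2j^{3/2}-O(j)},
\]
with constants depending on $\beta$. In particular, $N_jm_j/2\ge\sqrt{n_j}$ for large $j$, and Hoeffding's inequality gives
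\begin{equation}\label{step}
\mu_J(Z_j\cap G_{j+1}\cap G_j^c)\le(j^2+1)|T_j|\exp(-N_jm_j^2/8).
\end{equation}
Also, for large $J$, the event $Z_J$ implies $G_J$ $\mu_J$-a.e. There is $j_0\ge k$, independent of $J$, such that for $j\ge j_0$ all this applies and the right sides of (\ref{types}) and (\ref{step}) add up to at most $2^{-j}$. Consequently,
\[
\mu_J(G_j^c)\le2^{1-j}\quad\mbox{for }j_0\le j\le J.
\]

{\it Conclusion.} Let $\nu_z$ be a weak$^*$ limit point of $(\mu_J)$. It is a Gibbs state of $\beta\Phi$, because $L_{J+1}$ eventually misses every finite set and $\gamma_\Lambda^\tau$ is continuous in $\tau$. By the Borel--Cantelli lemma, $\nu_z$-a.e. configuration lies in $G_j$ for all large $j$.

Two patterns which differ on $L_k$ differ on every $L_j$, $j\ge k$, and their events $G_j$ are disjoint. So we have found $2^{|L_k|}$ mutually singular Gibbs states. Since $k$ is arbitrary, the compact convex set of Gibbs states has infinitely many extreme points.
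\end{proof}

It remains to see that the exponent in Theorem \ref{eq} cannot be lowered. For this we use Israel's method of producing long-range order \cite[Ch.~V]{Is}.

\begin{prop}\label{neg}
Let $\alpha<0$, $d\ge1$ and $E=\{-1,1\}$. There are invariant interactions on $\Z^d$ with $\|\Phi\|_\alpha$ arbitrarily small and more than one equilibrium state.
\end{prop}

\begin{proof}
Let $A\subset\Z^d$ have $n$ elements, with $n$ odd and large. Put $f:=\sgn\sum_{x\in A}\sigma_x$ and $I:=\{t:A\cap(A+t)=\emptyset\}$, and let $f_t:=f\cdot(f\circ S^t)$ for $t\in I$. For $a\in\ell^1(I)$, let $\Phi^a$ consist of all translates of the functions $a_tf_t$. Then
\[
\|\Phi^a\|_\alpha\le4n(2n-1)^\alpha\|a\|_{\ell^1}.
\]
The pressure $P(a)=\max_\mu\big(h_\mu(S)+\sum_ta_t\mu(f_t)\big)$ is convex and continuous in $a$.

Let $\nu$ be the product measure whose spins have mean $n^{-1/2}$. Then $h_\nu(S)\ge\log2-1/n$. By the central limit theorem, $\nu(f_t)=\nu(f)^2>2/5$ for large $n$. Thus
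\[
P(a)\ge P(0)-\frac1n+\nu(f)^2\sum_ta_t\quad\mbox{for all }a.
\]
In other words, the constant sequence $\nu(f)^2$ is a $1/n$-subgradient of $P$ at $0$. By the Br{\o}ndsted--Rockafellar theorem \cite{BR}, there are a point $a$ with $\|a\|_{\ell^1}\le5/n$ and a subgradient $(g_t)$ of $P$ at $a$ with $|g_t-\nu(f)^2|\le1/5$ for all $t$.

Suppose that $\Phi^a$ has a unique equilibrium state $\mu$. Then $\partial P/\partial a_t$ exists at $a$ and equals $\mu(f_t)$, so $\mu(f_t)=g_t>1/5$ for all $t\in I$. On the other hand, uniqueness makes $\mu$ ergodic and invariant under $\sigma\mapsto-\sigma$. So the averages of $\mu(f_t)$ over large cubes tend to $\mu(f)^2=0$, a contradiction. Finally, $\|\Phi^a\|_\alpha\le20(2n-1)^\alpha\to0$.
\end{proof}

\begin{cor}\label{sharp}
Let $d\ge1$ and $\alpha\in\mathbb R$, and consider invariant interactions on $\Z^d$ over arbitrary finite alphabets.\\
(i) There is $r>0$ such that $\|\Phi\|_\alpha<r$ implies uniqueness of the equilibrium state if and only if $\alpha\ge0$.\\
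(ii) There is $r>0$ such that $\|\Phi\|_\alpha<r$ implies uniqueness of the Gibbs state if and only if $\alpha\ge1/2$.
\end{cor}

\begin{proof}
The quantity $\|\Phi\|_\alpha$ increases with $\alpha$. So (i) follows from Theorem \ref{eq} and Proposition \ref{neg}, and (ii) follows from Theorems \ref{gibbs} and \ref{counter}.
\end{proof}

We now return to the setting of \cite{Wer}, where a square-root weight also suffices. Let $(w_e)_{e\in E}$ be contractions of a compact metric space $K$, and let $p_e\ge\delta>0$ be continuous functions on $K$ with $\sum_ep_e=1$. The associated Markov chain moves from $x$ to $w_ex$ with probability $p_e(x)$. The coding map
\[
F(\sigma):=\lim_{m\to-\infty}w_{\sigma_0}\circ\dots\circ w_{\sigma_m}x
\]
is continuous on $E^\Z$ and does not depend on $x$. The {\it generalized Markov measure} $M$ of an invariant probability measure $\mu$ is the law of the letters used by the stationary chain. It satisfies $F(M)=\mu$, and the conditional probability of $\sigma_{n+1}=e$ given $(\sigma_i)_{i\le n}$ is $p_e(F(S^n\sigma))$ (cf.\ Lemma 6 in \cite{Wer}).

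The next proof adapts the argument of Evans and Schulman \cite{ES} and of Polyanskiy and Wu \cite{PW} for noisy circuits. What we add is the treatment of infinitely many input sets of different sizes.

\begin{theo}\label{cms}
Suppose that $p_e\circ F=c_e+\sum_Ap_{e,A}$ with uniform convergence, where $c_e$ is a constant, $A$ runs over the non-empty finite subsets of $\{0,-1,\dots\}$, and $p_{e,A}$ is a function of $\sigma_A$. Put $\ell_A:=\big(\sum_e(\osc p_{e,A})^2\big)^{1/2}$. If
\[
\theta:=\sum_A|A|^{1/2}\ell_A<\sqrt{2\delta},
\]
then the CMS has a unique invariant probability measure, and $M$ is the only equilibrium state for the energy function $\log p_{\sigma_1}\circ F$.
\end{theo}

\begin{proof}
Let $M$ and $M'$ come from two invariant measures. For a finite $B\subset\Z$, let $D(B)$ be the relative entropy of the marginal of $M$ on $B$ with respect to that of $M'$. Then $D(B)\le|B|\log(1/\delta)$.

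Let $n+1=\max B$ and $B':=B\setminus\{n+1\}$. Condition both measures on the same value of $\sigma_{B'}$. Let $t_A$ be the total variation distance, and $d_A$ the relative entropy, of the resulting laws of $\sigma_{n+A}$. Relative entropy is at most the $\chi^2$-divergence. So, by the inequalities of Minkowski, Cauchy--Schwarz and Pinsker, the relative entropy of the resulting laws of $\sigma_{n+1}$ is at most
\[
\frac1\delta\Big(\sum_A\ell_At_A\Big)^2\le\frac\theta\delta\sum_A\frac{\ell_At_A^2}{|A|^{1/2}}\le\sum_Ar_Ad_A,\qquad r_A:=\frac{\theta\ell_A}{2\delta|A|^{1/2}}.
\]
Here $r:=\sum_Ar_A\le\sum_A|A|r_A=\theta^2/(2\delta)<1$. Average over $\sigma_{B'}$ with respect to $M$. The chain rule gives
\[
D(B)\le(1-r)D(B')+\sum_Ar_AD\big(B'\cup(n+A)\big).
\]

Let $(B_k)$ be the Markov chain of finite sets which starts at $B$, has the transition probabilities displayed on the right, and stops at $\emptyset$. Until the stopping time $T$, the drift of $|B_k|$ is at most $\theta^2/(2\delta)-1<0$. Hence $\mathbb ET<\infty$. Since $|B_k|$ falls by at most one in each step, $|B_k|\le(T-k)^+$. Therefore
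\[
D(B)\le\mathbb ED(B_k)\le\log(1/\delta)\,\mathbb E(T-k)^+\longrightarrow0.
\]
Thus $M=M'$, and the invariant measure is unique. By Theorem 2 in \cite{Wer}, uniqueness of the invariant measure implies that $M$ is the only equilibrium state.
\end{proof}

We end with some comments on the methods and on what remains open.

\begin{Remark}
The proof of Proposition \ref{main} belongs to the family of localization arguments of Eldan, Koehler and Zeitouni \cite{EKZ} and of Chen and Eldan \cite{CE}. Its recursion is of the trickle-down type studied in \cite{AKV}. The mixture (\ref{mix}) is related to the random-cluster expansion and to the field dynamics of \cite{CFYZ}. The step which removes the dependence on $|A|$ is to pin whole interaction sets, and to propagate (\ref{P1}) for functions of arbitrary sets of coordinates, not only for sums of one-site functions. Inequality (\ref{P2}) also says that, if $\|\Phi\|_0<1$, the heat-bath dynamics has spectral gap at least $1-\|\Phi\|_0$ in every finite volume and for every boundary condition.
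\end{Remark}

\begin{Remark}
Hierarchies of majorities, as in Theorem \ref{counter}, go back to the non-unique $g$-measures of Bramson and Kalikow \cite{BK} and of Berger, Hoffman and Sidoravicius \cite{BHS}. There the competing states are stationary. Here, for small $\beta$, Theorem \ref{eq} allows only one stationary state. So a unique equilibrium state need not be a unique Gibbs state, even if it is Bernoulli and the interaction is arbitrarily weak.

The uniqueness criteria for $g$-measures in \cite{JO,BCJO} restrict how far back the probabilities look. Theorem \ref{cms} restricts only how many coordinates each term involves. The one-sided Dobrushin condition of \cite{FM} yields a criterion of the same kind with the weight $|A|$.
\end{Remark}

\begin{Remark}
We have not found the best constant in Theorem \ref{eq}. A constant valid in all dimensions cannot exceed $2$, since the nearest-neighbour Ising model has $\|\Phi\|_0=4d\beta$ and its critical point satisfies $2d\beta_c\to1$ as $d\to\infty$ \cite{FSS}. Also, all energy functions above are continuous. Our results therefore do not decide the Gibbs property for the discontinuous energy functions which arise in \cite{Wer} when the maps contract only on average.
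\end{Remark}

\end{document}
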